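\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Small-time control of the cubic Schr\"odinger equation]
{Small-time global exact controllability of the cubic Schr\"odinger
equation from an arbitrary open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on flat tori and on closed negatively curved manifolds of
dimension $n\ge2$, the cubic Schr\"odinger equation, focusing or defocusing,
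can be driven from any smooth state to any other, in an arbitrarily short
time, by a smooth source supported in an arbitrarily small open set.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Beginning with \cite{KLU} for hyperbolic equations and \cite{FO}, \cite{LLLS}
for elliptic ones, nonlinear terms have been used to solve inverse problems
that were out of reach for linear equations. In this way Krupchyk and Uhlmann
\cite{KU}, and independently the authors of \cite{LLLS2}, recovered a
semilinear term from measurements on an arbitrarily small piece of the
boundary. The argument rests on two facts. Higher order derivatives of the
solution with respect to the data solve linear equations whose sources are
products of linear solutions. Such products span a dense set even when all the
factors are generated from the small piece \cite{DKSU}.

Here we apply this idea to a problem in control theory, by using the products
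as controls. Let $(M,g)$ be a smooth closed connected Riemannian manifold of
dimension $n\ge2$, let $\omega\subset M$ be open and non-empty, and let
$\kappa\in\R\setminus\{0\}$. Consider the equation
\begin{equation}\label{nls}
Pu:=i\p_tu+\Delta u-\kappa|u|^2u=f,\qquad \supp f\subset[0,T]\times\omega .
\end{equation}
The corresponding linear equation can be driven from any state to any other in
any time $T>0$ if every geodesic meets $\omega$, which is the geometric control
condition \cite{Leb}. For \eqref{nls}, a perturbation argument then handles
small states. Large states were treated in \cite{DGL}, \cite{Lau1} by first
damping the solution until it is small, which takes a time depending on its
size. The problem of \emph{small-time global controllability} asks whether
arbitrary states can be joined in an arbitrary time; see \cite{Lau2},
\cite{LM} for background. To our knowledge, even the existence of a control
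time independent of the states has remained open, already for smooth states on
the two-dimensional torus under the geometric control condition.

To state the result, we call a unit vector $\xi\in T_xM$ \emph{admissible} if
there are $\ell_-<0<\ell_+$ such that the geodesic
$\gamma_\xi(\ell)=\exp_x(\ell\xi)$ satisfies $\gamma_\xi(\ell_\pm)\in\omega$,
and no Jacobi field $J\not\equiv0$ along $\gamma_\xi$ with $J'(0)=0$ vanishes
at a point of $[\ell_-,\ell_+]$. Our assumption is:
\begin{itemize}
\item[(A)] at every point of $M$ there are two orthogonal admissible vectors.
\end{itemize}

\begin{thm}\label{thm_main}
Assume \textup{(A)}. For every $T>0$ and all $u_0,u_1\in C^\infty(M)$ there are
$f\in C_0^\infty((0,T)\times\omega)$ and a solution
$u\in C^\infty([0,T]\times M)$ of \eqref{nls} such that $u(0)=u_0$ and
$u(T)=u_1$.
\end{thm}

\begin{cor}\label{cor_any}
Let $M$ be a flat torus or a closed manifold of negative sectional curvature,
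of dimension $n\ge2$. Then \textup{(A)}, and hence the conclusion of
Theorem~\ref{thm_main}, holds for every non-empty open set $\omega\subset M$.
\end{cor}

Under the geometric control condition the states may be rough. The next result
includes the energy space on tori of dimensions two and three.

\begin{cor}\label{cor_sob}
Assume \textup{(A)}, and assume that every geodesic meets $\omega$. Let
$\sigma>(n-1)/2$, or let $M=\R^3/\Z^3$ and $\sigma=1$. For every $T>0$ and all
$u_0,u_1\in H^\sigma(M)$ there are $f\in L^2(0,T;H^\sigma)$ and a solution
$u\in C([0,T];H^\sigma)\cap L^2(0,T;L^\infty)$ of \eqref{nls} such that
$u(0)=u_0$ and $u(T)=u_1$.
\end{cor}

\begin{rem}
Theorem~\ref{thm_main} is false for $\kappa=0$. Let $M=S^2$ and
$\omega=\{|x_3|>\epsilon\}$ with $\epsilon$ small. Outside $\omega$, the
directions making an angle $\pi/4$ with the meridians are admissible, so (A)
holds. The normalized eigenfunctions $Y_k=c_k(x_1+ix_2)^k$ are $O(e^{-ck})$ on
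$\omega$. Hence a state that the linear equation drives to zero with
$f\in L^2$ satisfies $(u_0,Y_k)_{L^2}=O(e^{-ck})$, which fails for some smooth
$u_0$.
\end{rem}

\begin{rem}
The link with \cite{KU} is as follows. Let $u(0)=0$ and
$f=\sum_{j=1}^3\varepsilon_jf_j$, and let $v_j$ be the linear wave generated by
$f_j$. The third order linearization
$w=\p_{\varepsilon_1}\p_{\varepsilon_2}\p_{\bar\varepsilon_3}u|_{\varepsilon=0}$
solves
\[
(i\p_t+\Delta)w=2\kappa\,v_1v_2\overline{v_3},
\]
and this source is not confined to $\omega$. We take three fast pulses that
are created in $\omega$, meet once, and are absorbed in $\omega$. The time
integral of their product can be prescribed, to leading order, near the
meeting point. This constructive form of density allows us to erase the state
there. We carry the expansion to high order, for pulses large enough to erase
a state of size one, and then iterate.
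\end{rem}

\begin{rem}
We do not treat the circle, pairs $(M,\omega)$ violating (A), or rough states
in the absence of the geometric control condition.
\end{rem}

We close with some further references. Linear controllability from any open
set is known on tori, see \cite{AM}, and on negatively curved surfaces
\cite{DJN}; these results are not used here. Small states of \eqref{nls} on
tori are treated in \cite{RZ}. For large states in the defocusing case, with
$n\le3$ and geometric assumptions on $\omega$, see \cite{DGL}, \cite{Lau1},
\cite{Loy}, and \cite{LM}, where the control time on tori is bounded
logarithmically in the size of the data. Approximate controllability results
with controls that are not localized in space are given in \cite{Sar},
\cite{CXZ}, \cite{DN}.

Several ingredients of the proof come from elsewhere. Gaining controllability
from nonlinear terms is the principle behind Coron's return method \cite{Cor},
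the power series method \cite{CC}, and the method of Agrachev and Sarychev
\cite{AS}. Resonant rectangles of frequencies are used in \cite{CKSTT},
\cite{Sar}, and the creation of the zero mode by three waves in \cite{CDS}. Our
expansions belong to weakly nonlinear geometric optics \cite{JMR}, \cite{CDS}.
Interacting Schr\"odinger waves on manifolds are applied to an inverse problem
in \cite{LOSST}. The final iteration combines shrinking time intervals, as in
\cite{LR}, with smoothing of Nash--Moser type.

\section{Proof of Theorem \ref{thm_main}}

If $Pu=f$, then $\overline{u(T-t)}$ solves the same equation with the source
$\overline{f(T-t)}$. It is therefore enough to drive a given
$u_0\in C^\infty(M)$ to zero in an arbitrarily short time, by a control that
stays smooth when extended by zero. Admissibility is an open condition, so by
compactness (A) also holds for some open set $\omega_0\Subset\omega$. From now
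on admissibility refers to $\omega_0$.

\subsection{Rays and phases}\label{sec_phases}

\begin{lem}\label{lem_rays}
Let $x_0\in M$. There are real smooth functions $\varphi_1$, $\varphi_2$,
$\varphi_3=\varphi_1+\varphi_2$ near $x_0$, and compact intervals $I_1,I_2,I_3$
with $0$ in their interiors, such that the following holds, with
$X_j(s,y)=\exp_y(2s\nabla\varphi_j(y))$.
\begin{itemize}
\item[(i)] $\langle\nabla\varphi_1,\nabla\varphi_2\rangle=0$ near $x_0$, and
$\nabla^2\varphi_3(\nabla\varphi_1,\nabla\varphi_2)\ne0$ at $x_0$.
\item[(ii)] $d_yX_j(s,x_0)$ is invertible for $s\in I_j$, and
$X_j(s,x_0)\in\omega_0$ for $s\in\p I_j$.
\item[(iii)] $X_j(s,x_0)\ne X_k(s,x_0)$ if $j\ne k$ and $0\ne s\in I_j\cap I_k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\xi,\xi'\in T_{x_0}M$ be orthogonal and admissible, with parameters
$\ell_\pm$, $\ell'_\pm$. In a parallel orthonormal frame along $\gamma_\xi$,
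the matrix Jacobi field $Y$ with $Y(0)=I$, $Y'(0)=0$ is invertible on
$[\ell_-,\ell_+]$. The matrix Jacobi field with initial data $(0,I)$ equals
$Y(\ell)\int_0^\ell(Y^TY)^{-1}$, so $d\exp_{x_0}$ is invertible at $\ell\xi$
for $\ell\in[\ell_-,\ell_+]$. The regular points of $\exp_{x_0}$ that are
mapped to $x_0$ form a countable set. After a small rotation of the pair
$\xi,\xi'$, we may thus assume that $\gamma_\xi(\ell)\ne x_0$ for
$0\ne\ell\in[\ell_-,\ell_+]$.

For $\eta>0$, choose $\varphi_1$ with $\nabla\varphi_1=\xi$ and
$\nabla^2\varphi_1=\eta(\xi\otimes\xi'+\xi'\otimes\xi)$ at $x_0$. Let $\varphi$
solve $\langle\nabla\varphi_1,\nabla\varphi\rangle=0$ near $x_0$, with
$\varphi(\exp_{x_0}w)=\langle w,\xi'\rangle$ for small $w\perp\xi$. At $x_0$ we
have $\nabla\varphi=\xi'$, and $\nabla^2\varphi$ vanishes on
$\xi^\perp\times\xi^\perp$. Differentiating the equation for $\varphi$ gives
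$(\nabla^2\varphi)\xi=-\eta\xi$, so $\nabla^2\varphi=-\eta\,\xi\otimes\xi$.
Put
\[
\varphi_2=\epsilon\varphi,\qquad I_1=I_3=\tfrac12[\ell_-,\ell_+],\qquad
I_2=\tfrac1{2\epsilon}[\ell'_-,\ell'_+].
\]
The last quantity in (i) equals $\epsilon\eta$. The vector $d_yX_j(s,x_0)w$ is
the Jacobi field with initial data $(w,2(\nabla^2\varphi_j)w)$. By
admissibility we can fix $\eta$ so small that (ii) holds for $j=1,2$ and all
$\epsilon>0$. It then holds for $j=3$ if $\epsilon$ is small.

For small $\epsilon$, (iii) holds for the pair $1,3$, because $\exp_{x_0}$ is
injective on balls of a fixed radius centered at the points $2s\xi$,
$s\in I_1$. For the other two pairs it holds when $0<|s|\le s_0$, where $s_0$
depends only on the injectivity radius. If $s\in I_1$ and $|s|\ge s_0$, then
$X_1(s,x_0)$ and $X_3(s,x_0)$ stay a fixed distance away from $x_0$, while
$X_2(s,x_0)$ is within $O(\epsilon)$ of $x_0$.
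\end{proof}

For a closed ball $B$ centered at $x_0$, define the tubes
\[
\cT_j(B)=\{(s,X_j(s,y)):s\in I_j,\ y\in B\}\subset(-s_*,s_*)\times M,
\]
where $s_*$ is fixed and large. By (ii), there is a ball $B_0$ such that
$(s,y)$ are coordinates near each $\cT_j(B_0)$. There the method of
characteristics gives a smooth solution of
\[
\p_s\phi_j+|\nabla\phi_j|^2=0,\qquad \phi_j|_{s=0}=\varphi_j,
\]
with $\p_sX_j=2\nabla\phi_j\ne0$. Choose a real $\chi_j\in C^\infty(\R)$ with
support $I_j$, equal to $1$ near $0$, such that $X_j(s,x_0)\in\omega_0$ for
$s\in I_j\cap\supp(1-\chi_j)$.

For a \emph{label} $m\in\Z^3$, set $|m|=\sum|m_j|$, $[m]=\sum m_j$, and
\[
\phi_m=\sum m_j\phi_j,\qquad \cT_m(B)=\bigcap_{m_j\ne0}\cT_j(B),\qquad
\cT_0(B)=[-s_*,s_*]\times M .
\]
With $Q=i\p_s+h\Delta$, $h>0$, we have
\begin{equation}\label{conj}
Q(ae^{i\phi_m/h})=e^{i\phi_m/h}\big(-h^{-1}D_m+iL_m+h\Delta\big)a,
\end{equation}
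where
\[
D_m=\p_s\phi_m+|\nabla\phi_m|^2,\qquad
L_m=\p_s+2\nabla\phi_m\cdot\nabla+\Delta\phi_m .
\]
Let $\cR=\{0,e_1,e_2,e_3\}\subset\Z^3$ and $\nu=(1,1,-1)$. In subscripts we
write $j$ for $e_j$.

The function $\Psi=\phi_\nu=\phi_1+\phi_2-\phi_3$ satisfies
$\p_s\Psi=|\nabla\phi_3|^2-|\nabla\phi_1|^2-|\nabla\phi_2|^2$. By (i), both
$\Psi$ and $\p_s\Psi$ vanish at $s=0$. Hence
$\p_s\Psi=2\langle\nabla\phi_1,\nabla\phi_2\rangle+O(s^2)$, and one more
differentiation gives
\begin{equation}\label{Psi}
\Psi=s^2\psi(s,x),\qquad
\psi(0,x_0)=-2\nabla^2\varphi_3(\nabla\varphi_1,\nabla\varphi_2)(x_0)\ne0 .
\end{equation}

Given an integer $m_*$, we claim that there are a product neighborhood $W$ of
$(0,x_0)$ and a ball $B\subset B_0$ with the following properties. On
$\overline W$ all three phases are defined, $\psi\neq0$, and all $\chi_j$ equal
$1$. Two different tubes $\cT_j(B)$ meet only in $W$. The compact set
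\[
\Sigma=\bigcup_j\{(s,x)\in\cT_j(B):s\in\supp(1-\chi_j)\}
\]
lies in $(-s_*,s_*)\times\omega_0$. Finally, every label with $|m|\le m_*$ is
of one of three types:
\begin{itemize}
\item[(a)] $m\in\cR$, and $D_m=0$;
\item[(b)] $m=r+p\nu$ with $r\in\cR$, $0\ne p\in\Z$; here $\cT_m(B)\subset W$,
and $D_m/s$ is smooth and non-vanishing on $\overline W$;
\item[(c)] $m\notin\cR+\Z\nu$, and $D_m\ne0$ on $\cT_m(B)$.
\end{itemize}
Indeed, by (iii), for any $W$ the pairwise intersections of the tubes lie in
$W$ when $B$ is small. A label $r+p\nu$ with $p\ne0$ has at least two non-zero
entries, and
\[
D_{r+p\nu}=p(\p_s\Psi+2\langle\nabla\phi_r,\nabla\Psi\rangle)+p^2|\nabla\Psi|^2
=s\,(2p\psi+O(s)).
\]
Next, $D_{ke_j}=(k^2-k)|\nabla\phi_j|^2\ne0$ for $k\ne0,1$. For the remaining
labels $\cT_m(B)\subset W$, and with $k=m_1+m_3$, $l=m_2+m_3$,
\[
D_m(0,x_0)=(k^2-k)|\nabla\varphi_1(x_0)|^2+(l^2-l)|\nabla\varphi_2(x_0)|^2 .
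\]
This is positive unless $k,l\in\{0,1\}$, that is, unless $m\in\cR+\Z\nu$. Only
finitely many labels are involved, so the claim follows by taking first $W$
and then $B$ small.

\subsection{Amplitudes}

Functions will now depend on a small $h>0$, on $\delta\in(0,1]$, and on the
state to be controlled. All constants are uniform in these parameters. We
write $v\in S(M)$ if $\|v\|_{C^k(M)}\le C_kh^{-k/8}$ for all $k$. For
$1/8\le\theta\le1$ and a smooth function $a$ on $[-s_*,s_*]\times M$, we write
$a\in S_\theta$ if
\[
|\p_s^j\nabla^ka|\le C_{jk}h^{-\theta j-k/8}\quad\text{for all }j,k .
\]
On a tube these estimates have the same form in the coordinates $(s,y)$, in
which $L_j=\p_s+\Delta\phi_j$. In all constructions below, each constant for
the output depends on the input only through finitely many of its constants.

Put $\delta_m=\delta$ for $m\in\{e_1,e_2,e_3\}$ and $\delta_m=\delta^3$
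otherwise. Let $\cU^\mu_\theta$ be the class of finite sums
\[
U=\sum_m a_me^{i\phi_m/h},\qquad a_m\in\delta_mh^\mu S_\theta,\quad
\supp a_m\subset\cT_m(B'),
\]
where the set of labels and the concentric ball
$B'\subset\operatorname{int}B$ do not depend on the parameters. We always keep
a sum together with its decomposition, and in products we add labels. Then
\begin{equation}\label{alg}
\cU_\theta^{\mu}\cdot\cU_\theta^{\mu'}\cdot\overline{\cU_\theta^{\mu''}}
\subset\cU_\theta^{\mu+\mu'+\mu''},\qquad
|\p_s^j\nabla^kU|\le C_{jk}\delta h^{\mu-j-k}\quad(U\in\cU^\mu_\theta).
\end{equation}
Only the label $0$ contributes at $s=\pm s_*$. The sign $\equiv$ denotes
equality modulo elements of $\cU^0_{9/16}$ supported in $\Sigma$. These terms
will form the control. We set
\[
\alpha=7/16,
\]
and fix $\chi_0\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$.

\begin{lem}\label{lem_nonres}
Let $1/2\le\theta<\theta'\le9/16$ and $\mu\ge0$. Let $E\in\cU^\mu_\theta$ have
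only labels $m\notin\cR$ with $|m|\le m_*$. Then there are
$Z,E'\in\cU^{\mu+\alpha}_{\theta'}$ such that $QZ\equiv E+E'$ and $Z(-s_*)=0$.
Each label of $Z$ or $E'$ is a label of $E$ or belongs to $\cR$.
\end{lem}

\begin{proof}
By linearity we consider one term $ae^{i\phi_m/h}$ with $a\in S_\theta$, and
omit the factor $\delta^3h^\mu$. The operator $K=iL_m+h\Delta$ maps $S_\theta$
to $h^{-\theta}S_\theta$. If $m$ is of type (c), take the amplitude $-ha/D_m$.
By \eqref{conj} the error lies in $h^{1-\theta}S_\theta$, and
$1-\theta\ge\alpha$.

Let $m=r+p\nu$ be of type (b). Put $\rho=h^{1-\theta'}$, so that
$h^{1/2}\le\rho\le h^\alpha$. Split $a$ into the \emph{inner part}
$\chi_0(s/\rho)a$ and the \emph{outer part} $a'=(1-\chi_0(s/\rho))a$. Both are
in $S_\theta$. On $|s|\ge\rho$, the function $h/D_m$ satisfies the estimates of
$h^{\theta'}S_\theta$. Hence
\[
z'=-\frac h{D_m}\sum_{k<l}\Big(K\frac h{D_m}\Big)^ka'\in h^{\theta'}S_\theta
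\]
satisfies
\[
(-h^{-1}D_m+K)z'-a'=-\Big(K\frac h{D_m}\Big)^la'
\in h^{l(\theta'-\theta)}S_\theta .
\]
For a large fixed $l$, this takes care of the outer part.

We write the inner term as $be^{i\phi_r/h}$, with
$b=\chi_0(s/\rho)ae^{ip\Psi/h}$. By \eqref{Psi}, for $|s|\le2\rho$ and $j\ge2$,
\[
\nabla^k\frac\Psi h=O\Big(\frac{\rho^2}h\Big)=O(h^{-1/8}),\quad
\p_s\nabla^k\frac\Psi h=O(h^{-\theta'}),\quad
\p_s^j\nabla^k\frac\Psi h=O(h^{-2\theta'}).
\]
Thus $b\in S_{\theta'}$. For small $h$ its support lies in $\cT_r(B'')$, with
$B''$ slightly larger than $B'$, since all the tubes have the same section at
$s=0$. Solve $iL_rz=b$ with $z=0$ for $s<-2\rho$. Integration along the rays
gives $z\in\rho S_{\theta'}$. For the $s$-derivatives we use here the equation
and the inequality $1\le\rho h^{-\theta'}$. The error $h\Delta z$ belongs to
the same class. If $r=e_j$, we finally multiply $z$ by $\chi_j$, which adds an
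error supported in $\Sigma$.
\end{proof}

\subsection{One interaction}

If $u(t,x)=h^{-1/2}U(t/h-s_*,x)$, then
\begin{equation}\label{scale}
Pu=h^{-3/2}P_hU,\qquad P_hU=QU-\kappa|U|^2U .
\end{equation}
The next proposition erases a state near $x_0$. Elsewhere the state is only
multiplied by a phase, to leading order.

\begin{prop}\label{prop_one}
Let $x_0\in M$ and $N\ge1$. There is a ball $B$ centered at $x_0$ with the
following property. For each fixed $\beta\in C_0^\infty(\operatorname{int}B)$
and each $v\in\delta^3S(M)$ there are $U\in\cU^0_{9/16}$,
$E\in\cU^{N+2}_{9/16}$, and a real $\Theta_*\in S(M)$, such that
$P_hU\equiv E$, $U(-s_*)=h^{1/2}v$, and
\begin{equation}\label{erase}
h^{-1/2}U(s_*)-e^{-i\Theta_*}(1-\beta)v\in\delta^3h^{1/4}S(M).
\end{equation}
\end{prop}

\begin{proof}
Fix an integer $J$ with $J\alpha\ge N+2$, and take $B$ from
Section~\ref{sec_phases} with $m_*=3^{J+1}$. Put $\theta_k=1/2+k/(16J)$ for
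$0\le k\le J$. With $\psi_0=\psi(0,\cdot)$, let
\[
c=-2i\kappa\,(\pi/|\psi_0|)^{1/2}e^{i\pi(\operatorname{sgn}\psi_0)/4},
\]
which is smooth and non-vanishing on $B$.

\emph{Step 1. The three pulses.}
Let $\widetilde\beta\in C_0^\infty(\operatorname{int}B)$ equal $1$ on
$\supp\beta$. Solve $L_jw_j=0$ on the $j$th tube, with
\[
w_1(0)=-\delta^{-2}c^{-1}\beta v,\qquad w_2(0)=w_3(0)=\delta\widetilde\beta,
\]
and set
\[
V=\sum_{j=1}^3\chi_j^2|w_j|^2,\qquad
\Theta(s,x)=2\kappa\int_{-s_*}^sV(s',x)\,ds',\qquad \Theta_*=\Theta(s_*).
\]
Define real functions $\vartheta_j$ on the tubes by
\[
(\p_s+2\nabla\phi_j\cdot\nabla)\vartheta_j=\kappa(2V-\chi_j^2|w_j|^2),
\]
with $\vartheta_1(0)=\Theta(0)$ and $\vartheta_2(0)=\vartheta_3(0)=0$. Let
$a_j=\chi_jw_je^{-i\vartheta_j}$. Then $\Theta\in S_{1/8}$,
$a_j\in\delta S_{1/8}$, and
\begin{equation}\label{product}
c\,e^{i\Theta}a_1a_2\overline{a_3}\,\big|_{s=0}=-\beta v .
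\end{equation}
Put $U_0=\sum_{j=1}^3a_je^{i\phi_j/h}$. Outside $\Sigma$ we have
$iL_ja_j=\kappa(2V-|a_j|^2)a_j$, and the right hand side is the amplitude of
$\kappa|U_0|^2U_0$ with label $e_j$. Therefore
\[
P_hU_0\equiv-G+\sum_{j=1}^3h(\Delta a_j)e^{i\phi_j/h},
\]
where $G\in\cU^0_{\theta_0}$ collects the terms of $\kappa|U_0|^2U_0$ with
labels outside $\cR$. These labels all have $[m]=1$. Since $[\nu]=1$, the only
one of type (b) is $\nu$. Its amplitude is $2\kappa a_1a_2\overline{a_3}$.

\emph{Step 2. The effect of the product.}
Apply the proof of Lemma~\ref{lem_nonres}, with $\theta=\theta_0$,
$\theta'=\theta_1$, $\rho=h^{1-\theta_1}$, to all of $G$ except the inner term
\[
b=2\kappa\chi_0(s/\rho)\,a_1a_2\overline{a_3}\,e^{i\Psi/h}
\in\delta^3S_{\theta_1}.
\]
We get $Z_1,E'\in\cU^\alpha_{\theta_1}$, having only labels with $[m]=1$, such
that $QZ_1=G-b+E'$. Let
\[
a_0(s)=e^{-i\Theta(s)}\Big(h^{1/2}v-i\int_{-s_*}^se^{i\Theta}b\,ds'\Big).
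\]
Then $i\p_sa_0=2\kappa Va_0+b$, and $a_0\in\delta^3h^\alpha S_{\theta_1}$ as in
that proof.

To compute $a_0(s_*)$, first replace $e^{i\Theta}a_1a_2\overline{a_3}$ in the
integral by its value at $s=0$. The error is in $\delta^3\rho^2h^{-1/8}S(M)$.
Next replace $\Psi$ by $s^2\psi_0$. The error is in
$\delta^3\rho^4h^{-1}S(M)$. Both errors lie in $\delta^3h^{3/4}S(M)$. Since
$\rho^2/h$ is a negative power of $h$, stationary phase gives
\[
-2i\kappa\int\chi_0(s/\rho)e^{is^2\psi_0/h}\,ds=h^{1/2}c+O(h^\infty)
\quad\text{in }C^\infty(B).
\]
Together with \eqref{product}, this shows that
\begin{equation}\label{a0}
a_0(s_*)-h^{1/2}e^{-i\Theta_*}(1-\beta)v\in\delta^3h^{3/4}S(M).
\end{equation}

Set $U_1=U_0+a_0+Z_1$, where $a_0$ has label $0$, and let
\[
\cN(Z)=\kappa\big(2|U_0|^2Z+U_0^2\overline Z\big).
\]
By \eqref{alg}, $P_hU_1\equiv E_1\in\cU^\alpha_{\theta_1}$, where modulo
$\cU^{2\alpha}_{\theta_1}$,
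\[
E_1=\sum_{j=1}^3h(\Delta a_j)e^{i\phi_j/h}+E'-\cN(Z_1)
+\big(2\kappa Va_0-\cN(a_0)\big).
\]
The first three terms have only labels with $[m]=1$. In the last term the
amplitudes with label $0$ cancel. Thus the amplitude of $E_1$ with label $0$
lies in $\delta^3h^{2\alpha}S_{\theta_1}$.

\emph{Step 3. Higher order corrections.}
Suppose that for some $1\le k<J$ we have
\[
U_k-U_0\in\cU^\alpha_{\theta_k},\qquad
P_hU_k\equiv E_k\in\cU^{k\alpha}_{\theta_k},
\]
where the labels of $U_k$ and $E_k$ satisfy $|m|\le3^k$ and $|m|\le3^{k+1}$,
respectively. Denote the amplitudes of $E_k$ by $E_{k,m}$. We solve
\begin{equation}\label{z0}
i\p_sz_0-2\kappa Vz_0=-E_{k,0},\qquad z_0(-s_*)=0,
\end{equation}
and, on the tubes $j=1,2,3$, the real-linear system
\begin{equation}\label{zj}
iL_jz_j-\kappa\Big(2Vz_j+a_j^2\overline{z_j}
+4a_j\sum_{l\in\{1,2,3\}\setminus\{j\}}\operatorname{Re}(\overline{a_l}z_l)\Big)
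=-E_{k,j},\qquad z_j(0)=0 .
\end{equation}
Integration along the rays turns \eqref{zj} into a Volterra system, which has
a unique smooth solution. The function $z_j$ vanishes on each ray on which
$a_j$ and $E_{k,j}$ vanish. Differentiating in $x$ and applying Gronwall's
inequality, we obtain by induction on $q$ that
$|\nabla^qz_r|\le C_q\delta_rh^{k\alpha-q/8}$ for $r\in\cR$. The equations then
give the bounds for the $s$-derivatives. Hence
\[
Z'=z_0+\sum_{j=1}^3\chi_jz_je^{i\phi_j/h}\in\cU^{k\alpha}_{\theta_k}.
\]
The terms containing $\kappa$ in \eqref{z0}, \eqref{zj} are, outside
$\Sigma$, the negatives of the amplitudes of $\cN(Z')$ with labels in $\cR$.
Here we use that different tubes meet only in $W$, where all $\chi_j$ equal
$1$. The terms $h\Delta z_r$ gain a factor $h^{3/4}$. The terms of
$|U_k+Z'|^2(U_k+Z')-|U_k|^2U_k$ not accounted for by $\cN(Z')$ lie in
$\cU^{(k+1)\alpha}_{\theta_k}$. Consequently
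\[
P_h(U_k+Z')\equiv\widetilde E\mod\cU^{(k+1)\alpha}_{\theta_k},
\]
where $\widetilde E\in\cU^{k\alpha}_{\theta_k}$ is the part of $E_k-\cN(Z')$
with labels outside $\cR$.

Lemma~\ref{lem_nonres}, applied to $-\widetilde E$, gives
$Z''\in\cU^{(k+1)\alpha}_{\theta_{k+1}}$. By \eqref{alg}, the sum
$U_{k+1}=U_k+Z'+Z''$ satisfies the induction hypothesis with $k+1$ in place of
$k$.

Take $U=U_J$. All corrections made in Step 3 vanish at $s=-s_*$, and their
amplitudes with label $0$ lie in $\delta^3h^{2\alpha}S_{9/16}$. For $z_0$ at
$k=1$ this follows from \eqref{z0} and the end of Step 2. The other
contributions to the label $0$ are of order at least $2\alpha$ by
construction. Since $2\alpha>3/4$, \eqref{erase} follows from \eqref{a0}.
\end{proof}

\begin{prop}\label{prop_app}
For each integer $N\ge1$ there is $\tau_N>0$ with the following property. For
$v\in\delta^3S(M)$ and small $h$, there are
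$f\in C_0^\infty((0,\tau_Nh)\times\omega_0)$ and a function $u^a$ on
$[0,\tau_Nh]\times M$, continuous and piecewise smooth in $t$ with values in
$C^\infty(M)$, such that $u^a(0)=v$ and, for all $k$ and $t$,
\begin{gather*}
\|u^a(t)\|_{C^k(M)}\le C_k\delta h^{-1/2-k},\qquad
\|f\|_{C^k(\R\times M)}\le C_k\delta h^{-3/2-2k},\\
\|(Pu^a-f)(t)\|_{C^k(M)}+\|u^a(\tau_Nh)\|_{C^k(M)}\le C_kh^{N-k}.
\end{gather*}
\end{prop}

\begin{proof}
By compactness, choose finitely many balls as in Proposition~\ref{prop_one},
and cutoffs $\beta_l$ supported in their interiors, with
$\prod_l(1-\beta_l)=0$. Apply that proposition to these balls in succession,
each time starting from the final state of the previous application. All these
states lie in $\delta^3S(M)$. Multiplication by $e^{-i\Theta_*}(1-\beta_l)$
preserves $S(M)$, so by \eqref{erase} the last state lies in
$\delta^3h^{1/4}S(M)$.

Repeat the whole procedure with $\delta h^{1/12}$ in place of $\delta$, and so
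on. After $4N$ rounds the state lies in $h^NS(M)$. Rescale each piece by
\eqref{scale} and place the pieces on consecutive time intervals. On each
piece let $f=h^{-3/2}(P_hU-E)$, which is supported in the rescaled set
$\Sigma$. The estimates follow from \eqref{alg} and $\p_t=h^{-1}\p_s$.
\end{proof}

\subsection{Exact controllability}

We use the norms $\|v\|_{H^k}=\|(1-\Delta)^{k/2}v\|_{L^2}$. For smooth data and
source, \eqref{nls} has a unique local smooth solution. By the Moser product
estimate,
\begin{equation}\label{tame}
\|u(t)\|_{H^k}\le\exp\Big(C_k\int_0^t\|u\|_{L^\infty}^2\Big)
\Big(\|u(0)\|_{H^k}+\int_0^t\|f\|_{H^k}\Big),
\end{equation}
and the solution continues as long as it remains bounded. Let $\Pi_h$ be the
spectral projection onto $\{(1-\Delta)^{1/2}\le h^{-1/8}\}$. For an integer
$A\ge A_0:=\max(n,16)$, put
\[
N_A=64(A+1)+1,\qquad k_A=16N_A .
\]

\begin{lem}\label{lem_step}
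Let $A\ge A_0$ and $R\ge1$, and let $h$ be small depending on $A$ and $R$.
Suppose that $0<\delta\le1$ and that $v\in C^\infty(M)$ satisfies
\[
\|\Pi_hv\|_{H^n}\le R\delta^3,\qquad \|v\|_{H^{k_A}}\le h^{-k_A/16}.
\]
Then there are $\tau\le h^{1/2}$, $f\in C_0^\infty((0,\tau)\times\omega_0)$,
and a smooth solution of $Pu=f$ on $[0,\tau]\times M$ with $u(0)=v$, such that
\[
\|u\|_{L^\infty}\le C\delta h^{-1/2}+h,\qquad
\|f\|_{C^j}\le C_j\delta h^{-3/2-2j}\quad\text{for all }j,
\]
and, with $h'=h^{64}$,
\[
\|u(\tau)\|_{L^2}\le(h')^{A+1},\qquad
\|u(\tau)\|_{H^{k_A}}\le(h')^{-k_A/16}.
\]
The constants $C$, $C_j$ are independent of $h$, $\delta$, and $v$.
\end{lem}

\begin{proof}
Write $N=N_A$ and $k=k_A$. By Sobolev embedding,
$\|\Pi_hv\|_{C^j}\le C_jR\delta^3h^{-j/8}$, so Proposition~\ref{prop_app}
applies to $\Pi_hv$. Take $u^a$, $f$, and $\tau=\tau_Nh$ from it. Let $u$ solve
$Pu=f$, $u(0)=v$, and put $z=u-u^a$. Then
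\[
\|z(0)\|_{L^2}\le h^{k/8}\|v\|_{H^k}\le h^N .
\]
As long as $\|z\|_{L^\infty}\le h$, both $u$ and $u^a$ are bounded by
$Ch^{-1/2}$, and the $L^2$ energy estimate gives
\[
\frac d{dt}\|z\|_{L^2}\le Ch^{-1}\|z\|_{L^2}+Ch^N .
\]
Since $\tau=O(h)$, we get $\|z\|_{L^2}\le Ch^N$. For the same reason the
exponential factor in \eqref{tame} is bounded, so
$\|u\|_{H^k}+\|z\|_{H^k}\le h^{-3k}$ for small $h$. By interpolation,
\[
\|z\|_{L^\infty}\le C\|z\|_{L^2}^{1-n/k}\|z\|_{H^k}^{n/k}
\le Ch^{N/2-3n}\le h/2 .
\]
This bound holds in particular at $t=0$. By continuity, $u$ exists and these
estimates hold on all of $[0,\tau]$. Finally,
$\|u(\tau)\|_{L^2}\le Ch^N\le h^{64(A+1)}$, and $h^{-3k}\le(h')^{-k/16}$.
\end{proof}

We say that a pair $(v,h)$ has \emph{level} $A$ if $v$ is smooth and
\[
h\le h(A),\qquad \|v\|_{L^2}\le h^A,\qquad \|v\|_{H^{k_A}}\le h^{-k_A/16},
\]
where $h(A)\le1/2$ will be fixed presently. For such a pair,
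$\|\Pi_hv\|_{H^n}\le h^{A-n/8}\le h^{3A/4}$. Thus Lemma~\ref{lem_step} applies
with $R=1$ and $\delta=h^{A/4}$ if $h(A)$ is small. Decreasing $h(A)$, we
obtain
\begin{equation}\label{small}
\begin{gathered}
\|u\|_{L^\infty}\le1,\qquad \|f\|_{C^j}\le h\quad\text{for }j\le A/8-2,\\
\|f\|_{C^j}\le C_{A,j}h^{-2j}\quad\text{for all }j .
\end{gathered}
\end{equation}
The pair $(u(\tau),h^{64})$ again has level $A$. We can therefore repeat the
step indefinitely, obtaining pairs $(v_q,h_q)$ with $h_{q+1}=h_q^{64}$ and
$\|v_q\|_{L^2}\le h_q^{A+1}$ for $q\ge1$. The total time is at most
$\sum h_q^{1/2}<\infty$. By \eqref{tame} and \eqref{small}, for every $j$,
\[
\|v_q\|_{H^j}\le Ch_{q-1}^{-2j}=Ch_q^{-j/32},
\]
with $C$ independent of $q$. Taking $j=k_{A+1}$, we see that $(v_q,h_q)$ has
level $A+1$ for all large $q$. Hence finitely many steps lead from level $A$ to
level $A+1$.

Now let $u_0\in C^\infty(M)$. For every sufficiently small $h$,
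Lemma~\ref{lem_step} applies to $u_0$ with $A=A_0$, $\delta=1$, and
$R=1+\|u_0\|_{H^n}$. It produces a pair of level $A_0$. From there we pass
through the levels $A_0,A_0+1,\dots$, making at least one and finitely many
steps at each. The steps fill a time interval $[0,T_*)$ with $T_*\le2h^{1/2}$.

By \eqref{small}, all derivatives of the resulting control $f$ tend to zero as
$t\to T_*$. Its extension by zero is thus smooth and supported in
$(0,T_*]\times\overline{\omega_0}$. The solution $u$ is bounded on
$[0,T_*)\times M$, so it extends smoothly beyond $T_*$. Its $L^2$ norms at the
ends of the steps tend to zero, and therefore $u(t)=0$ for $t\ge T_*$. Since
$h$ can be taken arbitrarily small, Theorem~\ref{thm_main} is proved. \qed

\section{Proofs of Corollaries \ref{cor_any} and \ref{cor_sob}}

\begin{proof}[Proof of Corollary \ref{cor_any}]
In nonpositive curvature, $|J|^2$ is convex for every Jacobi field $J$. If
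$J'(0)=0$, it follows that $|J|\ge|J(0)|$. Thus $\xi$ is admissible as soon as
$\gamma_\xi$ meets $\omega$ at both a positive and a negative time.

Fix $x\in M$, and let $O$ be the open set of unit vectors at $x$ whose forward
ray meets $\omega$. We claim that $O$ is dense in the unit sphere. On a flat
torus, almost every direction gives a dense ray. In negative curvature, the
geodesic flow is ergodic, so the unit vectors with dense forward orbit are
dense in the unit tangent bundle. Given a unit vector $\xi$ at $x$, choose such
a vector $\xi''$ close to $\xi$. In the universal cover there is a unit vector
$\xi'$ at $x$, also close to $\xi$, whose ray is asymptotic to that of $\xi''$.
The distance from $\gamma_{\xi''}(\ell)$ to this ray tends to zero as
$\ell\to\infty$; see \cite{Bal} for these standard facts. Hence $\xi'\in O$,
which proves the claim.

The set $O\cap(-O)$ is open and dense. So are its preimages under the two
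projections from the manifold of orthonormal pairs at $x$ onto the sphere.
These preimages intersect, which gives (A).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sob}]
By Theorem~\ref{thm_main} and time reversal, it suffices to drive
$u_0\in H^\sigma$ to some smooth state in an arbitrarily short time $\tau\le1$.
We use two known estimates. First, for some $p>2$,
\begin{equation}\label{str}
\|e^{it\Delta}v\|_{L^p(0,1;L^\infty)}\le C\|v\|_{H^\sigma}.
\end{equation}
For $\sigma>(n-1)/2$ this follows from the Strichartz estimates of \cite{BGT}
and Sobolev embedding. On $\R^3/\Z^3$ it holds with $p=10/3$ and any
$\sigma>9/10$, by Bernstein's inequality and the bound
$\|e^{it\Delta}v\|_{L^{10/3}([0,1]\times M)}\le C_\epsilon\|v\|_{H^\epsilon}$
of \cite{BD}.

Second, choose a real $\zeta\in C_0^\infty(\omega)$ such that every geodesic
meets $\{\zeta\ne0\}$. This is possible by compactness. There are $T_0$ and $C$
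such that, for small $h$ and all $w$ with spectrum in
$\{1/2\le h\sqrt{-\Delta}\le2\}$,
\[
\|w\|_{L^2}^2\le\frac Ch\int_0^{hT_0}\|\zeta e^{it\Delta}w\|_{L^2}^2\,dt .
\]
This is the semiclassical observability estimate \cite{Leb}, \cite{Lau2}, a
consequence of Egorov's theorem and G\aa rding's inequality. Summing over
consecutive time intervals, we may replace $h^{-1}\int_0^{hT_0}$ by
$\tau^{-1}\int_0^\tau$ when $hT_0\le\tau$. We then sum over the blocks of a
smooth dyadic decomposition. The commutator of $\zeta$ with a block gains one
derivative, and we obtain
\[
\|w\|_{H^{-\sigma}}^2\le\frac C\tau\int_0^\tau
\|\zeta e^{it\Delta}w\|_{H^{-\sigma}}^2\,dt+C\|w\|^2_{H^{-\sigma-1/2}}
\]
for $w$ in the range of $\Pi^\perp=1_{[\Lambda,\infty)}(\sqrt{-\Delta})$. Here
$\Lambda$ is large depending on $\tau$, and $C$ is independent of $\tau$. For
large $\Lambda$ the last term is absorbed. By duality, there is a bounded
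linear map $K:H^\sigma\to L^2(0,\tau;H^\sigma)$, whose values are supported in
$\supp\zeta$, such that
\[
\Pi^\perp\int_0^\tau e^{-it\Delta}(Kv)(t)\,dt=\Pi^\perp v,\qquad
\|Kv\|_{L^1(0,\tau;H^\sigma)}\le C\|v\|_{H^\sigma},
\]
again with $C$ independent of $\tau$.

For $u\in X=C([0,\tau];H^\sigma)\cap L^p(0,\tau;L^\infty)$, set
\begin{align*}
f_u&=K\Big(-iu_0-\kappa\int_0^\tau e^{-it\Delta}|u|^2u\,dt\Big),\\
\Phi(u)(t)&=e^{it\Delta}\Big(u_0-i\int_0^te^{-it'\Delta}
\big(f_u+\kappa|u|^2u\big)\,dt'\Big).
\end{align*}
The product estimate in $H^\sigma\cap L^\infty$ gives
\[
\big\||u|^2u-|\tilde u|^2\tilde u\big\|_{L^1(0,\tau;H^\sigma)}
\le C\tau^{1-2/p}(\|u\|_X+\|\tilde u\|_X)^2\|u-\tilde u\|_X .
\]
By \eqref{str}, $\Phi$ is therefore a contraction on a ball of $X$ of radius
$C\|u_0\|_{H^\sigma}$ when $\tau$ is small. Its fixed point solves $Pu=f_u$,
$u(0)=u_0$, and satisfies $\Pi^\perp u(\tau)=0$. Thus $u(\tau)$ is smooth.
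\end{proof}

\end{document}
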